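\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pk}{\mathsf{p}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Lattice points in analytic convex bodies]{Lattice points in analytic convex bodies:\\ beyond the exponent $d-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

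\begin{abstract}
For $d\geq5$, the number of lattice points in a ball of radius $T$ in $\R^d$ differs from its volume by an error whose optimal bound is $O(T^{d-2})$. We prove that, for $d\geq7$, ellipsoids are the only analytic strictly convex bodies for which this exponent occurs: for every other such body, the error is $O(T^{d-2-\delta})$ with $\delta>0$. This extends the Davenport--Lewis theorem on gaps from quadratic forms to all analytic strictly convex norms. For smooth bodies whose Fubini--Pick form does not vanish, every $\delta<\frac{d-2}{7d+1}$ is admissible. We also show that an open and dense set of smooth bodies has exponent at most $d-(1-o(1))\log_2d$. The main step is a moment estimate for the symplectic lattices attached to the Hessian of the support function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The counting problem: setting and main results}
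We use the following vocabulary for convex bodies of $\R^d$.

\begin{definition}
A compact convex body is \emph{strictly convex} if its boundary is a $\mathcal C^\infty$ hypersurface with positive principal curvatures. It is \emph{analytic} if this hypersurface is real-analytic.
\end{definition}

Throughout, $K$ is a strictly convex body with $0$ in its interior, and $K_0$ is a point or a strictly convex body. The Finsler distance from $K_0$ to $x$ is $d_K(K_0,x):=\inf\{t>0: x\in K_0+tK\}$, and we write $\|x\|_K:=d_K(\{0\},x)$. Our subject is the remainder
\[
E(T):=\sharp\{x\in\Z^d:\ d_K(K_0,x)\leq T\}-\Vol(K_0+TK),\qquad T\to+\infty .
\]
The Laplace transform of the distribution of the lengths $d_K(K_0,x)$ is the Poincar\'e series studied by Dang, Guedes Bonthonneau, L\'eautaud and Rivi\`ere~\cite{DGLR}. For analytic bodies, they continue it across the imaginary axis. Its pole at the origin corresponds to the polynomial $\Vol(K_0+TK)$, and $E(T)$ is the combined effect of its infinitely many other singularities. We are concerned with the size of this effect.

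Call $K$ a \emph{rational ellipsoid} if $\|x\|_K^2$ is proportional to an integral quadratic form. For such a body and $K_0=\{0\}$, the counting function jumps only $O(T^2)$ times in $[T,2T]$, so $E(T)$ is not $o(T^{d-2})$. The exponent $d-2$ has therefore been the goal of the theory in high dimension, see~\cite{ISS,IKKN}. Our first result shows that, among analytic bodies, it is specific to ellipsoids.

\begin{theorem}\label{t:analytic}
Let $d\geq7$ and assume that $K$ is analytic and is not an ellipsoid. Then there exists $\delta>0$, depending only on $K$, such that
\begin{equation}\label{e:main}
E(T)=O\big(T^{d-2-\delta}\big).
\end{equation}
\end{theorem}

No arithmetic assumption is made, and the statement holds for any lattice after a linear change of variables. It gives a three-term expansion of the counting function, whose coefficients are the mixed volumes found in the three leading polar terms of the Poincar\'e series~\cite{DGLR}. Let $h_K(\xi):=\max_{x\in K}\xi\cdot x$ be the support function. Applied to the polar body, the theorem gives a remainder $O(T^{d-2-\delta})$ in the Weyl law for the operator $h_K(D_x)$ on the torus.

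Davenport and Lewis~\cite{DL} conjectured that the gaps between the values of an irrational positive definite quadratic form in $d\geq5$ variables tend to zero. Bentkus and G\"otze~\cite{BG99} ($d\geq9$) and G\"otze~\cite{Got} ($d\geq5$) proved this by showing that $E(T)=o(T^{d-2})$ for centered ellipsoids that are not rational. Together with Theorem~\ref{t:analytic}, this settles the question for all analytic strictly convex norms in dimension at least seven.

\begin{corollary}\label{c:DL}
Let $d\geq7$, let $K=-K$ be analytic and let $K_0=\{0\}$. The following are equivalent:
\begin{enumerate}
\item $K$ is not a rational ellipsoid;
\item $E(T)=o(T^{d-2})$;
\item the gaps between consecutive elements of $\{\|x\|_K^2:x\in\Z^d\}$ tend to zero.
\end{enumerate}
\end{corollary}

Theorem~\ref{t:analytic} follows from a result on smooth bodies. Fix a Euclidean norm on the space of cubic forms on $\R^d$. For $z\neq0$, view $D^2h_K(z)$ and $D^3h_K(z)$ as a quadratic and a cubic form, and set
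\begin{equation}\label{e:pick}
\pk(z):=\min_{\mu\in(\R^d)^*}\big\|D^3h_K(z)-\mu\cdot D^2h_K(z)\big\| .
\end{equation}
This is the distance to a subspace of constant dimension, so $\pk^2$ is smooth, and it is analytic when $K$ is. The function $\pk$ is homogeneous of degree $-2$. It measures the Fubini--Pick form of the polar hypersurface $\{h_K=1\}$, which is the obstruction to third order contact with a quadric.

\begin{theorem}\label{t:smooth}
Let $d\geq7$.
\begin{enumerate}
\item\label{i:finite} If $\pk^2$ has no zero of infinite order, then~\eqref{e:main} holds for some $\delta=\delta(K)>0$.
\item\label{i:explicit} If $\pk$ does not vanish, then~\eqref{e:main} holds for every $\delta<\delta_d:=\frac{d-2}{7d+1}$.
\end{enumerate}
\end{theorem}

Note that $\frac1{10}\leq\delta_d<\frac17$. We do not claim that this value is optimal, and our argument gives no exponent below $d-2$ when $d\leq6$.

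\begin{remark}
The number $\delta$ in Theorem~\ref{t:analytic} cannot be independent of $K$. Suppose that $\partial K$ has contact of order $m>3(d-1)$ with the unit sphere at a point $\omega$, and take $K_0=\{0\}$. The lattice points with $T\leq|x|\leq2T$ making an angle at most $T^{-3/m}$ with $\omega$ lie on $O(T^2)$ spheres. One of these spheres carries $\gtrsim T^{d-2-3(d-1)/m}$ of them. Their norms $\|x\|_K$ lie in an interval of length $O(T^{-2})$, across which the volume varies by $O(T^{d-3})$. Hence $\delta\leq3(d-1)/m$. Taking contact of infinite order, one sees that the hypothesis in Item~\eqref{i:finite} cannot be dropped.
\end{remark}

\subsection{Higher order jets and generic bodies}
If $K=\{P\leq1\}$ for an integral form $P$ of degree $k$ and $K_0=\{0\}$, counting jumps shows that $E(T)$ is not $o(T^{d-k})$. Our last result says that, in high dimension, a generic condition on the jets of order $k$ almost gives this exponent. The condition is explicit, see Definition~\ref{d:rank}.

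\begin{theorem}\label{t:generic}
Let $k\geq3$ and $d\geq16k$. For $K$ in an open and dense set of strictly convex bodies, for the $\mathcal C^\infty$ topology, one has
\[
E(T)=O\big(T^{d-k+k^22^k/d}\big).
\]
In particular, for large $d$, an open and dense set of bodies satisfies $E(T)=O(T^{d-\log_2d+2\log_2\log_2d+2})$.
\end{theorem}

\subsection{Related results}
For general strictly convex bodies, the classical bound is Hlawka's $O(T^{d-2+2/(d+1)})$~\cite{Hla}. Kr\"atzel and Nowak, M\"uller~\cite{Mul} and Guo~\cite{Guo} improved it by van der Corput's method, and Guo's exponent for $d\geq4$ is
\[
d-2+\frac{d^2+3d+8}{d^3+d^2+5d+4}.
\]
We refer to~\cite{IKKN} for a survey. Sharper results are available for bodies with additional structure, such as ellipsoids~\cite{BG99,Got,BGHM} and certain bodies defined by polynomials with a diagonal part~\cite{BG01}. We are not aware of an earlier bound with exponent below $d-2$ under assumptions on the local geometry of $\partial K$ alone.

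Our method owes much to the work on ellipsoids. The idea of bounding a quadratic exponential sum by the number of short vectors of a symplectic lattice, and of averaging this number, comes from G\"otze~\cite{Got} and from Buterus, G\"otze, Hille and Margulis~\cite{BGHM}. See~\cite{KMW} for a recent development. The passage from subspaces to lattices in Section~\ref{s:lattices} is the system of inequalities of Eskin, Margulis and Mozes~\cite{EMM}. In these works the lattice moves in a group orbit attached to one quadratic form. Here it depends on $d$ parameters, and the gain comes from the way the form varies with them. Replacing a smooth phase by Taylor polynomials on short boxes is classical, see for instance~\cite{BI}. Finally, the dimension count in Section~\ref{s:generic} is similar to that of Gressman~\cite{Gre} for cubic forms.

\subsection{Sketch of the proofs}
After Poisson summation, the decisive sums are $\sum_{|\xi|\sim T}e^{2\pi iTh_K(\xi)}$. The phase is essentially quadratic on boxes of side $R=T^{1/3}$. The sum over the box centered at $Tz$ is controlled by the number $\cN_R(z)$ of short vectors in a lattice of $\R^{2d}$. The exponent $d-2$ corresponds to the bound $\int\cN_R^{1/2}\lesssim R^{(d-6)/2}$, and we must improve on it by a power of $R$.

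The number $\cN_R(z)$ is large when a rational subspace $V$ nearly meets the graph of $D^2h_K(z)$ in high dimension. Suppose that $\dim V=i\leq d$ and that the intersection has codimension $c$ in $V$ for $z$ in a hypersurface. The contribution of $V$ is then about $R^{i/2-c-2}$. Curvature rules out $c=0$ for large $i$. The only remaining case that reaches $R^{(d-6)/2}$ is $(i,c)=(d,1)$. In that case the trilinear form $D^3h_K$ vanishes on a product of three hyperplanes, which forces $\pk=0$. Away from the zeros of $\pk$ we thus obtain $R^{(d-7)/2}$. The zeros of $\pk$ form a thin cone, which we handle by averaging along its rays first.

Theorem~\ref{t:generic} is independent of this analysis. It follows from van der Corput's method with shifts in all directions.

\subsection{Organization of the article}
Section~\ref{s:reduction} bounds $E(T)$ by an average over lattices, states the main technical result, Proposition~\ref{p:main}, and deduces Theorems~\ref{t:analytic} and~\ref{t:smooth} from it. Section~\ref{s:subspace} studies a single subspace, and Section~\ref{s:lattices} completes the proof of Proposition~\ref{p:main}. Theorem~\ref{t:generic} is proved in Section~\ref{s:generic}. Appendix~\ref{a:cover} contains a covering lemma.

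We write $e(t)=e^{2\pi it}$. Implied constants may depend on $d$, $K$, $K_0$ and on fixed parameters such as $\eps$.

\section{Rewriting the remainder as an average over lattices}\label{s:reduction}

We assume $d\geq7$ until the end of Section~\ref{s:lattices}, and we set
\[
\Omega:=\{\tfrac12\leq|z|\leq2\},\qquad \Omega':=\{\tfrac14\leq|z|\leq4\}.
\]

\subsection{Derivatives of the support function}
For $z\neq0$, let $A(z):=D^2h_K(z)$, let $C_z:=D^3h_K(z)$, seen as a symmetric trilinear form, and let $B_z(w):=dA(z)w=C_z(w,\cdot,\cdot)$. We identify symmetric matrices with bilinear forms. Since $h_K$ is homogeneous of degree one,
\begin{equation}\label{e:euler}
A(z)z=0,\qquad C_z(z,\cdot,\cdot)=-A(z),\qquad C_z(z,z,\cdot)=0 .
\end{equation}
By strict convexity, $A(z)$ is positive definite on $z^\perp$, uniformly for $z\in\Omega'$.

\begin{lemma}\label{l:geometry}
The following statements hold, the first two uniformly for $z\in\Omega'$.
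\begin{enumerate}
\item\label{i:invertible} There is a unit vector $w_*$ with $|\det B_z(w_*)|\gtrsim1$.
\item\label{i:three} For any linear hyperplanes $Y_1,Y_2,Y_3$, the restriction of $C_z$ to $Y_1\times Y_2\times Y_3$ has norm $\gtrsim\pk(z)$.
\item\label{i:berwald} If $\pk$ vanishes identically, then $K$ is an ellipsoid.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{i:invertible} Take a unit vector $y\perp z$ and a small $t\neq0$. By~\eqref{e:euler}, in the splitting $\R z\oplus z^\perp$,
\[
B_z(z+ty)=\begin{pmatrix}0&-t(A(z)y)^T\\-tA(z)y&-A(z)|_{z^\perp}+O(t)\end{pmatrix}.
\]
The lower right block is invertible, and its Schur complement is $t^2A(z)(y,y)+O(t^3)\neq0$. Uniformity follows by compactness.

\eqref{i:three} Let $\epsilon$ be the norm of the restriction. As $\pk$ is bounded, we may assume that $\epsilon$ is small. There is a unit vector $y\in Y_2\cap Y_3\cap z^\perp$, and
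\[
1\lesssim|C_z(z,y,y)|\lesssim\epsilon+\dist(z,Y_1).
\]
Hence $z$ is uniformly transverse to $Y_1$, and likewise to $Y_2$ and $Y_3$. So there are bounded linear forms $\mu_j$ with $y-\mu_j(y)z\in Y_j$ for all $y\in\R^d$. By~\eqref{e:euler},
\[
C_z\big(y-\mu_1(y)z,\,y-\mu_2(y)z,\,y-\mu_3(y)z\big)=C_z(y,y,y)+(\mu_1+\mu_2+\mu_3)(y)\,A(z)(y,y).
\]
The left-hand side is $O(\epsilon|y|^3)$, whence $\pk(z)\lesssim\epsilon$.

\eqref{i:berwald} Let $h_K(z)=1$. Near $z$, the boundary $\{h_K=1\}$ of the polar body consists of the points $sz+y$ with $y\in\ker dh_K(z)$ and
\[
s=1-\tfrac12A(z)(y,y)-\tfrac16C_z(y,y,y)+O(|y|^4).
\]
The Fubini--Pick form at $z$ is a multiple of the trace-free part of the cubic term with respect to the quadratic term. It thus vanishes when $\pk(z)=0$. By the Maschke--Pick--Berwald theorem~\cite[Ch.~II]{NS}, a connected hypersurface with nondegenerate second fundamental form and identically zero Fubini--Pick form lies in a quadric. Hence the polar body is an ellipsoid, and so is $K$.
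\end{proof}

\subsection{Decomposing the remainder}
For $R>0$ and a symmetric matrix $B$, define symplectic maps of $\R^d\times\R^d$ by
\[
a_R(x,y):=(R^{-1}x,Ry),\qquad u(B)(x,y):=(x,y-Bx).
\]
They satisfy $a_Ru(B)=u(R^2B)a_R$. Given a unimodular lattice $\Gamma\subset\R^{2d}$, we set
\[
\cN_R(z):=\sharp\{\zeta\in a_Ru(A(z))\Gamma:\ |\zeta|\leq1\}.
\]
Taking differences, one sees that every ball of radius $\frac12$ contains at most $\cN_R(z)$ points of the lattice $a_Ru(A(z))\Gamma$. In particular,
\begin{equation}\label{e:crude}
\cN_{R'}(z)\lesssim\max(R/R',R'/R)^{2d}\cN_R(z).
\end{equation}

To a radius $T$ and a frequency $M$ we attach
\begin{equation}\label{e:parameters}
\lambda:=\frac MT,\qquad R_*:=(TM)^{\frac16}=T^{\frac13}\lambda^{\frac16},\qquad \Gamma:=\lambda^{-\frac12}\Z^d\times\lambda^{\frac12}\Z^d,
\end{equation}
and the quantity
\begin{equation}\label{e:defE}
\cE(T,M):=T^{d-1}\lambda^{\frac{d-2}4}R_*^{-\frac d2}\int_\Omega\cN_{R_*}(z)^{\frac12}\,dz .
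\end{equation}

\begin{lemma}\label{l:decomposition}
Let $0<\delta,\eps\leq\frac17$. For large $T$,
\[
|E(T)|\lesssim T^{d-2-\delta}+\log T\ \sup\big\{\cE(T',M):\ |T'-T|\leq1,\ T^{\frac35}\leq M\leq T^{1+\delta+\eps}\big\}.
\]
\end{lemma}

\begin{proof}
Put $J=T^{1+\delta}$, and let $\chi_T$ be the indicator function of $K_0+TK$. Choose a smooth $\rho\geq0$ of integral one supported in $K\cap(-K)$, and set $\rho_J=J^d\rho(J\,\cdot)$. Then $\chi_{T-1/J}*\rho_J\leq\chi_T\leq\chi_{T+1/J}*\rho_J$, and Poisson summation gives
\[
|E(T)|\lesssim\frac{T^{d-1}}J+\max_{T'=T\pm1/J}\Big|\sum_{\xi\in\Z^d\setminus\{0\}}\widehat\chi_{T'}(\xi)\widehat\rho(\xi/J)\Big|.
\]
We now write $T$ for $T'$. The bodies $K+tK_0$, $0\leq t\leq1$, form a compact family of strictly convex bodies. By stationary phase~\cite[\S7.7]{Hor}, for $|\xi|\geq\frac12$,
\[
\widehat\chi_T(\xi)=T^d\sum_\pm b_\pm(T\xi)\,e\big(\mp Th_K(\pm\xi)\mp h_{K_0}(\pm\xi)\big),
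\]
where $b_\pm$ are symbols of order $-\frac{d+1}2$, uniformly in $T$. We make a dyadic decomposition. Up to conjugation or to the change $\xi\to-\xi$, each piece has the form
\begin{equation}\label{e:piece}
T^{\frac{d-1}2}M^{-\frac{d+1}2}S,\qquad S=\sum_{\xi\in\Z^d}b(\xi/M)\,e\big(Th_K(\xi)+h_{K_0}(\xi)\big).
\end{equation}
Here $b$ is supported in $\{\frac23\leq|z|\leq\frac32\}$, and each of its derivatives is $O_N((1+M/J)^{-N})$ for every $N$. The pieces with $M>JT^\eps$ are negligible. Estimated trivially, those with $M<T^{3/5}$ contribute $O(T^{4(d-1)/5})$, which is $O(T^{d-11/5})$ since $d\geq7$.

For the other values of $M$, put $H:=(M^2/T)^{1/3}=R_*\lambda^{1/2}$, so that $1\leq H^2\leq M$. Let $\psi$ be smooth, supported in the unit ball and of integral one. Then
\[
S=\frac{M^d}{H^d}\int_\Omega S_z\,dz,\qquad S_z:=\sum_\xi\psi\Big(\frac{\xi-Mz}H\Big)b(\xi/M)\,e\big(Th_K(\xi)+h_{K_0}(\xi)\big).
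\]
Expand $Th_K$ to second order and $h_{K_0}$ to first order at $Mz$. Since $TH^3/M^2=1$ and $H^2/M\leq1$, both remainders have bounded derivatives in the variable $(\xi-Mz)/H$. Hence
\[
S_z=\sum_\xi\psi_z\Big(\frac{\xi-Mz}H\Big)e\Big(\frac{A(z)(\xi,\xi)}{2\lambda}+\ell_z\cdot\xi\Big),
\]
with $\ell_z\in\R^d$ and with $\psi_z$ in a bounded set of $\mathcal C_c^\infty$. We expand $|S_z|^2$, call $l$ the difference of the two summation variables, and apply Poisson summation in the remaining variable. This gives
\[
|S_z|^2\lesssim H^d\sum_{|l|\leq2H}\ \sum_{k\in\Z^d}\big(1+H|k-\lambda^{-1}A(z)l|\big)^{-3d}\lesssim H^d\cN_{R_*}(z),
\]
because the points $\big(l/H,\,H(k-\lambda^{-1}A(z)l)\big)$ form the lattice $a_{R_*}u(A(z))\Gamma$. Thus~\eqref{e:piece} is at most a constant times $(TM)^{\frac{d-1}2}H^{-\frac d2}\int_\Omega\cN_{R_*}^{1/2}=\cE(T,M)$.
\end{proof}

\subsection{Main technical result}
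The next statement, proved in Sections~\ref{s:subspace} and~\ref{s:lattices}, bounds the growth in $R$ of the integral in~\eqref{e:defE}.

\begin{proposition}\label{p:main}
Let $\eps>0$ and $1\leq R_0\leq R$. For a measurable set $Z\subset\Omega$, let $Z^+$ be its neighborhood of radius $R_0^{-2}/8$. The following estimates hold with constants that depend only on $K$ and $\eps$.
\begin{enumerate}
\item\label{i:ray} For every unit vector $\omega$,
\[
\int_{3/8}^3\cN_R(s\omega)^{\frac12}ds\lesssim R^\eps\Big(\frac R{R_0}\Big)^{\frac{d-4}2}\int_{1/4}^4\cN_{R_0}(s\omega)^{\frac12}ds .
\]
\item\label{i:all} For every $Z$,
\[
\int_Z\cN_R^{\frac12}\lesssim R^\eps\Big(\frac R{R_0}\Big)^{\frac{d-6}2}\int_{Z^+}\cN_{R_0}^{\frac12}.
\]
\item\label{i:good} If $0<\kappa\leq1$ and $\pk\geq\kappa$ on $Z^+$, then
\[
\int_Z\cN_R^{\frac12}\lesssim\kappa^{-C_\eps}R^\eps\Big(\frac R{R_0}\Big)^{\frac{d-7}2}\int_{Z^+}\cN_{R_0}^{\frac12}.
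\]
\end{enumerate}
\end{proposition}

\subsection{End of the proof of Theorems~\ref{t:analytic} and~\ref{t:smooth}}
We use the parameters~\eqref{e:parameters} in the range of Lemma~\ref{l:decomposition}, and we write $T$ for $T'$. The number $\cN_R(z)$ counts pairs $(l,k)\in\Z^d\times\Z^d$, each of which satisfies
\begin{equation}\label{e:pairs}
|l|\leq R\lambda^{\frac12},\qquad|k-\lambda^{-1}A(z)l|\leq(R\lambda^{\frac12})^{-1}.
\end{equation}
Set $\lambda_+:=\max(1,\lambda)$. From~\eqref{e:pairs} and $M\gtrsim T^{3/5}$ we obtain
\begin{equation}\label{e:start}
\cN_{R_0}\lesssim\lambda_+^{\frac d2}\quad\text{and}\quad \frac{R_*}{R_0}\gtrsim T^{\frac1{15}}\qquad\text{for }R_0=\max(1,\lambda^{-\frac12}).
\end{equation}

\begin{proof}[Proof of Item~\eqref{i:explicit} of Theorem~\ref{t:smooth}]
We apply Lemma~\ref{l:decomposition} with $\delta=\delta_d$, and Item~\eqref{i:good} of Proposition~\ref{p:main} with $Z=\Omega$ and a fixed $\kappa$. If $\lambda\leq1$, then~\eqref{e:start} gives
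\[
\cE(T,M)\lesssim T^{d-1+\eps}\lambda^{\frac{d-2}4}R_*^{-\frac72}\leq T^{d-\frac{13}6+\eps},
\]
which is sufficient.

If $\lambda\geq1$, we start instead from $R_0:=\lambda^{d/(2d-4)}\leq R_*$. Put $q:=\lambda^{1/(d-2)}$, so that $R_0\lambda^{1/2}=q^{d-1}$. Since $A(z)z=0$, the inequalities~\eqref{e:pairs} with $R=R_0$ imply
\[
|k|\lesssim q,\qquad |k\cdot z|\lesssim q^{1-d}.
\]
Two solutions with the same $k$ differ by a vector $l$ such that
\[
|l|\lesssim q^{d-1},\qquad\dist(l,\R z)\lesssim q^{-1}.
\]
Let $n_1(z)$ and $n_2(z)$ be the numbers of such $k$ and such $l$. Then $\cN_{R_0}\leq n_1n_2$, and
\[
\int_{\Omega'}n_1\lesssim1+\sum_{0<|k|\lesssim q}\frac{q^{1-d}}{|k|}\lesssim1,\qquad
\int_{\Omega'}n_2\lesssim1+\sum_{0<|l|\lesssim q^{d-1}}(q|l|)^{1-d}\lesssim1 .
\]
By the Cauchy--Schwarz inequality, $\int_{\Omega'}\cN_{R_0}^{1/2}\lesssim1$. Hence
\[
\cE(T,M)\lesssim T^{d-1+\eps}\lambda^{\frac{d-2}4}R_*^{-\frac72}R_0^{-\frac{d-7}2}=T^{d-\frac{13}6+\eps}\lambda^{\frac{d+13}{6(d-2)}}.
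\]
As $\lambda\lesssim T^{\delta_d+\eps}$, this is $O(T^{d-2-\delta_d+2\eps})$, and $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Item~\eqref{i:finite} of Theorem~\ref{t:smooth}]
Let $r:=T^{-\eta}$, where $\eta\in(0,\frac1{15})$ is chosen below. Let $R_0$ be as in~\eqref{e:start} and put $R_1:=r^{-1/2}R_0\leq R_*$. By Lemma~\ref{l:cover}, there is $m$ such that the set
\[
Z_0:=\{z\in\Omega':\ \pk(z/|z|)^2\leq r^m\}
\]
is covered by $O(r^{3/4-d})$ cubes of side $r$. Set $Z_1:=\{z\in\Omega:\dist(z,Z_0)\leq r\}$ and $Z_2:=\Omega\setminus Z_1$. Below, $Z_j^+$ is the neighborhood of $Z_j$ of radius $R_1^{-2}/8\leq r/8$.

On $Z_2^+$ we have $\pk\geq r^m$ for large $T$. We apply Item~\eqref{i:good} of Proposition~\ref{p:main} between $R_1$ and $R_*$, with $\eps=\frac1{60}$. With~\eqref{e:crude} and~\eqref{e:start}, we obtain a constant $C$ independent of $\eta$ such that
\[
\int_{Z_2}\cN_{R_*}^{\frac12}\lesssim r^{-C}T^{\frac1{60}}\Big(\frac{R_*}{R_0}\Big)^{\frac{d-7}2}\lambda_+^{\frac d4}\lesssim T^{C\eta-\frac1{60}}R_*^{\frac{d-6}2}\lambda_+^{\frac d4}.
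\]
We fix $\eta$ so small that $C\eta-\frac1{60}\leq-\frac\eta8$.

The set $Z_0$ is the intersection of $\Omega'$ with a cone. Hence, if a ray from the origin meets $Z_1^+$, its whole intersection with $\Omega$ lies within $O(r)$ of $Z_0$. The directions of these rays thus form a set of measure $O(r^{3/4})$. We apply Item~\eqref{i:all} between $R_1$ and $R_*$, and then Item~\eqref{i:ray} between $R_0$ and $R_1$ on each such ray, both with $\eps=\eta/16$. This gives
\[
\int_{Z_1}\cN_{R_*}^{\frac12}\lesssim T^{\frac\eta8}\Big(\frac{R_*}{R_1}\Big)^{\frac{d-6}2}\Big(\frac{R_1}{R_0}\Big)^{\frac{d-4}2}r^{\frac34}\lambda_+^{\frac d4}
\leq T^{-\frac\eta8}R_*^{\frac{d-6}2}\lambda_+^{\frac d4}.
\]
Inserting both bounds in~\eqref{e:defE}, we find
\[
\cE(T,M)\lesssim T^{d-2-\frac\eta8}\lambda^{\frac{d-4}4}\lambda_+^{\frac d4}\leq T^{d-2-\frac\eta8}\lambda_+^{\frac d2}.
\]
Finally, we use Lemma~\ref{l:decomposition} with $\delta=\eps=\eta/(16d)$. Then $\lambda_+^{d/2}\lesssim T^{\eta/16}$, and~\eqref{e:main} follows.
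\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:analytic} and Corollary~\ref{c:DL}]
If $K$ is analytic and is not an ellipsoid, then $\pk^2$ is analytic on the connected set $\R^d\setminus\{0\}$, and it is not identically zero by Lemma~\ref{l:geometry}. It thus has no zero of infinite order, and Theorem~\ref{t:smooth} applies.

In the corollary, (1) implies (2) by Theorem~\ref{t:analytic} and, for ellipsoids, by G\"otze's theorem recalled in the introduction. For fixed $\eps>0$, the shell $\{T^2<\|x\|_K^2\leq T^2+\eps\}$ has volume $\asymp\eps T^{d-2}$, so (2) implies (3). For a rational ellipsoid the values $\|x\|_K^2$ lie in a discrete subgroup of $\R$, so (3) implies (1).
\end{proof}

\section{Analyzing a single subspace}\label{s:subspace}

For a linear subspace $V\subset\R^{2d}$ and an invertible map $g$, let $\cJ(g,V)$ be the factor by which $g$ multiplies volumes on $V$. It satisfies $\cJ(gg',V)=\cJ(g,g'V)\cJ(g',V)$. This section proves the following counterpart of Proposition~\ref{p:main}.

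\begin{proposition}\label{p:local}
Uniformly for $z\in\Omega'$, $V\subset\R^{2d}$ and $R\geq1$, one has
\begin{align}
\int_{-1}^1\cJ\big(a_Ru(B_z(tz/|z|)),V\big)^{-\frac12}dt&\lesssim R^{\frac{d-4}2}\log(2R),\label{e:loc1}\\
\int_{|w|\leq1}\cJ\big(a_Ru(B_z(w)),V\big)^{-\frac12}dw&\lesssim R^{\frac{d-6}2}\log(2R).\label{e:loc2}
\end{align}
If moreover $0<\kappa\leq\min(1,\pk(z))$, then
\begin{equation}\label{e:loc3}
\int_{|w|\leq1}\cJ\big(a_Ru(B_z(w)),V\big)^{-\frac12}dw\lesssim\kappa^{-4}R^{\frac{d-7}2}\log(2R).
\end{equation}
\end{proposition}

\subsection{Preliminary reduction}
If $\det g=1$, then $\cJ(g,V)=\cJ((g^{-1})^T,V^\perp)$. If $g$ is symplectic, then $(g^{-1})^T=J_0^{-1}gJ_0$, where $J_0$ is the standard complex structure. Hence $\cJ(g,V)=\cJ(g,J_0V^\perp)$, and we may assume from now on that $i:=\dim V\leq d$.

For a symmetric matrix $B$, let $\theta_1(B,V)\geq\dots\geq\theta_i(B,V)\geq0$ be the singular values of
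\[
F_B:V\to\R^d,\qquad F_B(x,y):=y-Bx,
\]
and set $\theta_0:=1$. These are Lipschitz functions of $B$. All matrices below range over a bounded set, so that
\begin{equation}\label{e:norm}
|\zeta|\asymp|x|+|F_B\zeta|\qquad\text{for }\zeta=(x,y)\in V.
\end{equation}
It follows that $|a_Ru(B)\zeta|^2\asymp R^{-2}|\zeta|^2+R^2|F_B\zeta|^2$ for $R\geq1$, whence
\begin{equation}\label{e:jacobian}
\cJ(a_Ru(B),V)\asymp R^{-i}\prod_{j=1}^i\big(1+R^2\theta_j(B,V)\big).
\end{equation}
In particular, $\cJ(a_Ru(B),V)\gtrsim R^{2j-i}|P|$ for every minor $P$ of size $j$ of $F_B$.

We also need a rescaling. For $0<\eta\leq1$ and a symmetric matrix $B_1$, put $V':=a_{\eta^{-1/2}}u(B_1)V$. Then
\begin{equation}\label{e:rescale}
\begin{aligned}
\cJ\big(a_Ru(B_1+\eta B),V\big)&\gtrsim\eta^{\frac i2}\cJ\big(a_{R\sqrt\eta}\,u(B),V'\big),\\
\theta_j(B,V')&\asymp\min\big(1,\eta^{-1}\theta_j(B_1+\eta B,V)\big).
\end{aligned}
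\end{equation}
The first line follows from $a_Ru(B_1+\eta B)=a_{R\sqrt\eta}\,u(B)\,a_{\eta^{-1/2}}u(B_1)$. For the second, let $\zeta'\in V'$ be the image of $\zeta\in V$ and let $F=F_{B_1+\eta B}$. Then $F_B\zeta'=\eta^{-1/2}F\zeta$, and $|\zeta'|\asymp\eta^{1/2}|\zeta|+\eta^{-1/2}|F\zeta|$ by~\eqref{e:norm}. The min-max principle gives the claim.

\subsection{Averaging along a line}

\begin{lemma}\label{l:line}
Let $\nu\in\{0,1\}$, let $\mathcal B$ be a compact set of symmetric matrices of rank at least $d-\nu$, and let $0<\theta_*\leq1$. For $B\in\mathcal B$, $0\leq c\leq i$ and $R\geq1$, uniformly in $V$,
\[
\int_{\{|t|\leq1:\ \theta_c(tB,V)\geq\theta_*\}}\cJ(a_Ru(tB),V)^{-\frac12}dt\lesssim\big(R^{\frac i2-c-2}+R^{\frac\nu2}\big)\log(2R).
\]
\end{lemma}

\begin{proof}
The triples $(V,B,t)$ under consideration form a compact set. It is thus enough to prove the bound in a neighborhood, independent of $R$, of one such triple $(V_0,B_0,t_0)$. Let $F=F_{t_0B_0}$ on $V_0$, let $c'\geq c$ be its rank, and put $m:=i-2c'$. By~\eqref{e:jacobian}, $\cJ\gtrsim R^{-m}$ near our triple. This suffices if $m\leq\nu$.

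Suppose that $m':=m-\nu\geq1$. The derivative of $F_{tB_0}$ in $t$ is $(x,y)\mapsto-B_0x$. The projection $(x,y)\mapsto x$ is injective on $\ker F$, which has dimension $i-c'$. So the derivative induces a map $\ker F\to\R^d/\operatorname{Im}F$ of rank at least $(i-c'-\nu)-c'=m'$. In suitable bases, $F_{tB_0}$ thus has a square submatrix
\[
\begin{pmatrix}I_{c'}+O(t-t_0)&O(t-t_0)\\O(t-t_0)&(t-t_0)I_{m'}\end{pmatrix},
\]
whose determinant vanishes to order exactly $m'$ at $t_0$.

Extend the basis of $V_0$ continuously to nearby subspaces. Near our triple, the corresponding minor $P(t)$ satisfies $|P^{(m')}(t)|\gtrsim1$. The usual sublevel set estimate then gives $|\{t:|P(t)|\leq s^{m'}\}|\lesssim s$. By~\eqref{e:jacobian}, we also have $\cJ\gtrsim R^{-m}(1+R^{2m'}|P(t)|)$. The integral over a neighborhood of $t_0$ is therefore
\[
\lesssim R^{\frac m2}\int_0^1(1+R^2s)^{-\frac{m'}2}ds .
\]
If $m'=1$, this is $O(R^{m/2-1})=O(1)$. If $m'\geq2$, it is $O(R^{m/2-2}\log(2R))$, and $m\leq i-2c$.
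\end{proof}

\subsection{The parameters of small rank}
We now fix $z\in\Omega'$ and write $F(w):=F_{B_z(w)}$ and $\theta_j(w):=\theta_j(B_z(w),V)$. The second estimate below is the one that distinguishes $K$ from an ellipsoid.

\begin{lemma}\label{l:measure}
For every $\eta>0$, the following estimates hold uniformly in $z$ and $V$.
\begin{enumerate}
\item\label{i:rank0} If $i\geq4$, then $\big|\{|w|\leq3:\theta_1(w)\leq\eta\}\big|\lesssim\eta^3$.
\item\label{i:rank1} If $i=d$ and $0<\kappa\leq\min(1,\pk(z))$, then $\big|\{|w|\leq2:\theta_2(w)\leq\eta\}\big|\lesssim\kappa^{-4}\eta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small and that the sets are nonempty. Let $X(x,y):=x$.

\eqref{i:rank0} By~\eqref{e:norm}, $X$ is bounded below on $V$. If $w,w'$ belong to the set, then $|B_z(w-w')x|\lesssim\eta|x|$ for all $x\in X(V)$. Pairing with $z$ and using~\eqref{e:euler}, we get
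\[
|A(z)x\cdot(w-w')|\lesssim\eta|x|\lesssim\eta|A(z)x|\qquad\text{for }x\in X(V)\cap z^\perp .
\]
These vectors $A(z)x$ fill a space of dimension at least $i-1\geq3$. The projection of our set to this space has diameter $O(\eta)$, which proves the claim.

\eqref{i:rank1} For dyadic $\rho\lesssim1$, let $W_\rho$ be the part of the set where $\rho\leq\theta_1<2\rho$, and take $w_1\in W_\rho$. Choose orthonormal bases of $V$ and $\R^d$ in which $F(w_1)=\operatorname{diag}(\theta_1(w_1),\dots,\theta_d(w_1))$. Write $F(w)=(F_{jk}(w))_{j,k=1,2}$ in blocks of sizes $1$ and $d-1$. Let $Q$ be the ball of center $w_1$ and radius $c_0\kappa\rho$, where $c_0$ is a small constant. On $Q$ we have $F_{11}\asymp\rho$, $\theta_1\asymp\rho$ and $F_{12},F_{21}=O(c_0\kappa\rho)$. Consider the Schur complement
\[
\Sigma(w):=F_{22}(w)-F_{21}(w)F_{11}(w)^{-1}F_{12}(w).
\]
Its entries are minors of size two divided by $F_{11}$, so $\|\Sigma\|\lesssim\theta_2$ on $Q$. The second term in $\Sigma$ has Lipschitz constant $O(c_0\kappa)$ on $Q$.

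Let $V_1\subset V$ and $Y_3\subset\R^d$ be spanned by the last $d-1$ vectors of the two bases. Since $\theta_2(w_1)\leq\eta$, \eqref{e:norm} shows that $X$ is bounded below on $V_1$. Hence $Y_2:=X(V_1)$ is a hyperplane. The map $F_{22}$ is affine, and its linear part sends $w$ to the bilinear form $-C_z(w,X\,\cdot,\cdot)$ on $V_1\times Y_3$. By Item~\eqref{i:three} of Lemma~\ref{l:geometry}, this linear part has norm $\gtrsim\kappa$ on every hyperplane $Y_1$. Its second singular value is therefore $\gtrsim\kappa$. If $c_0$ is small enough, we obtain a two-dimensional plane $\Pi$ such that
\[
\|\Sigma(w)-\Sigma(w')\|\gtrsim\kappa|w-w'|\qquad\text{for }w,w'\in Q\text{ with }w-w'\in\Pi .
\]
Thus $W_\rho\cap Q$ meets each translate of $\Pi$ in a set of diameter $O(\eta/\kappa)$, and
\[
|W_\rho\cap Q|\lesssim\kappa^{-4}\eta^2\rho^{-2}|Q| .
\]
Cover $W_\rho$ by such balls with bounded overlap. By Item~\eqref{i:rank0}, their total measure is $O(\rho^3)$, so $|W_\rho|\lesssim\kappa^{-4}\eta^2\rho$. We sum over $\rho$, the set $\{\theta_1=0\}$ being negligible.
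\end{proof}

\subsection{Proof of Proposition~\ref{p:local}}
The matrix $B_z(z)=-A(z)$ has rank $d-1$. Hence~\eqref{e:loc1} is Lemma~\ref{l:line} with $\nu=1$ and $c=0$.

Next, foliate the unit ball by lines parallel to the vector $w_*$ of Lemma~\ref{l:geometry}. We apply Lemma~\ref{l:line} with $\nu=0$ on each line, after moving its base point to the origin by~\eqref{e:rescale} with $\eta=1$. For every $\gamma\geq\max(0,\frac i2-c-2)$, this gives
\begin{equation}\label{e:ball}
\int_{\{|w|\leq1:\ \theta_c(w)\geq\theta_*\}}\cJ\big(a_Ru(B_z(w)),V\big)^{-\frac12}dw\lesssim R^\gamma\log(2R).
\end{equation}
If $i\leq d-3$, the choice $c=0$, $\gamma=\frac{d-7}2$ proves both~\eqref{e:loc2} and~\eqref{e:loc3}.

Now let $d-2\leq i\leq d$ and $c\in\{1,2\}$. Let $\eta$ run over the numbers $2^nR^{-2}\leq1$, $n\geq0$. We split the unit ball into the sets $U_\eta:=\{\eta\leq\theta_c<2\eta\}$, where the lower bound is omitted for the smallest $\eta$ and the upper bound is omitted for the largest. Cover $U_\eta$ by balls of radius $\eta$, centered in $U_\eta$ and with bounded overlap. These balls lie in $\{|w|\leq2:\theta_c\leq C\eta\}$.

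On such a ball, with center $w_1$, write $w=w_1+\eta w'$ and use~\eqref{e:rescale} with $B_1=B_z(w_1)$. If $\eta>R^{-2}$, then $w\in U_\eta$ implies $\theta_c(B_z(w'),V')\gtrsim1$. So~\eqref{e:ball} applies to $V'$, with $R\sqrt\eta$ in place of $R$. If $\eta=R^{-2}$, the resulting bound holds trivially, since $R\sqrt\eta=1$. Summing over the balls, we obtain
\begin{equation}\label{e:levels}
\int_{|w|\leq1}\cJ\big(a_Ru(B_z(w)),V\big)^{-\frac12}dw\lesssim R^\gamma\log(2R)\sum_\eta\eta^{\frac\gamma2-\frac i4}\,\big|\{|w|\leq2:\theta_c\leq C\eta\}\big| .
\end{equation}

Take first $c=1$ and $\gamma=\max(0,\frac{i-6}2)$. Then $\frac\gamma2-\frac i4\geq-\frac32$, and the sum is bounded by Item~\eqref{i:rank0} of Lemma~\ref{l:measure}. This proves~\eqref{e:loc2}, and it also proves~\eqref{e:loc3} when $i\leq d-1$. For $i=d$, take $c=2$ and $\gamma=\frac{d-7}2$. Then $\frac\gamma2-\frac i4=-\frac74$, and the sum is $O(\kappa^{-4})$ by Item~\eqref{i:rank1} of the same lemma. This proves~\eqref{e:loc3}. \qed

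\section{From subspaces to lattices and proof of Proposition~\ref{p:main}}\label{s:lattices}

\subsection{A height function}
We follow the construction of~\cite[\S5]{EMM}. Let $\Lambda$ be a unimodular lattice of $\R^{2d}$, and write $|\Delta|$ for the covolume of a subgroup $\Delta$ in its span. For $0\leq i\leq2d$, choose a subgroup $\Delta_i$ of rank $i$ and of least covolume. Let $V_i$ be its span and set $\alpha_i(\Lambda):=|\Delta_i|^{-1}$. We use two standard facts. First, by Minkowski's second theorem, the number of points of $\Lambda$ in the unit ball is comparable to $\max_i\alpha_i(\Lambda)$. Second~\cite[Lemma~5.6]{EMM}, if $\Delta\neq\Delta'$ are primitive subgroups of rank $i$ whose intersection has rank $i-j$, then
\begin{equation}\label{e:submodular}
|\Delta|^{-1}|\Delta'|^{-1}\leq\alpha_{i-j}(\Lambda)\,\alpha_{i+j}(\Lambda).
\end{equation}
For $D\geq1$, define
\[
\Phi(\Lambda):=\max_{0\leq i\leq2d}D^{-i(2d-i)}\alpha_i(\Lambda).
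\]

\begin{lemma}\label{l:height}
If $\det g=1$ and $\cJ(g,V)\geq D^{-1}$ for every subspace $V$, then
\[
\Phi(g\Lambda)\leq\Phi(\Lambda)\max_{0\leq i\leq2d}\cJ(g,V_i)^{-1}.
\]
\end{lemma}

\begin{proof}
Let $\Delta\subset\Lambda$ be primitive of rank $i$. If $\Delta=\Delta_i$, then $D^{-i(2d-i)}|g\Delta|^{-1}\leq\Phi(\Lambda)\cJ(g,V_i)^{-1}$. Otherwise, by~\eqref{e:submodular} and $|\Delta_i|\leq|\Delta|$, there is $j\geq1$ such that
\[
D^{-i(2d-i)}|g\Delta|^{-1}\leq D^{1-i(2d-i)}\big(\alpha_{i-j}(\Lambda)\alpha_{i+j}(\Lambda)\big)^{\frac12}\leq D^{1-j^2}\Phi(\Lambda)\leq\Phi(\Lambda).
\]
Since $\cJ(g,V_0)=1$, the lemma follows.
\end{proof}

\subsection{Iteration over the scales}
We first prove Item~\eqref{i:good} of Proposition~\ref{p:main}. Let $\eps'>0$ be small, and put $\gamma:=\frac{d-7}2$ and $\varrho:=\max(4,R^{\eps'})$. Take $D=(C\varrho)^{2d}$, with $C$ so large that Lemma~\ref{l:height} applies to $g=a_\varrho u(B_z(w))$ whenever $z\in\Omega'$ and $|w|\leq1$. Set
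\[
\phi_r(z):=\Phi\big(a_ru(A(z))\Gamma\big)^{\frac12}.
\]
For $r\geq\varrho$, Taylor's formula gives
\[
a_{\varrho r}\,u\big(A(z+r^{-2}w)\big)=u\big(O(\varrho^2r^{-2})\big)\cdot a_\varrho u(B_z(w))\cdot a_ru(A(z)).
\]
The first factor is bounded, so it changes each $\alpha_i$, and hence $\Phi$, by a factor bounded independently of $D$. By Lemma~\ref{l:height} and~\eqref{e:loc3}, for $z\in Z^+$,
\[
\int_{|w|\leq1}\phi_{\varrho r}(z+r^{-2}w)\,dw\lesssim\kappa^{-4}\varrho^\gamma\log\varrho\ \phi_r(z).
\]
Let $Y$ be a measurable set whose neighborhood $Y'$ of radius $r^{-2}$ lies in $Z^+$. We have $Y\subset Y'+r^{-2}w$ for every $|w|<1$. Integrating the last inequality over $z\in Y'$ thus yields
\begin{equation}\label{e:step}
\int_Y\phi_{\varrho r}\leq C\kappa^{-4}\varrho^\gamma\log\varrho\int_{Y'}\phi_r .
\end{equation}

Put $r_n:=\varrho^{n+1}R_0$ and $n_0:=\lfloor\log(R/R_0)/\log\varrho\rfloor$. Then $n_0\leq1/\eps'$ and $R<r_{n_0}\leq\varrho R$. Since $\sum_nr_n^{-2}\leq R_0^{-2}/15$, we may apply~\eqref{e:step} $n_0$ times, starting from $Y=Z$, without leaving $Z^+$. Hence
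\[
\int_Z\phi_{r_{n_0}}\leq(C\kappa^{-4}\log\varrho)^{1/\eps'}\Big(\frac R{R_0}\Big)^\gamma\int_{Z^+}\phi_{r_0}.
\]
By~\eqref{e:crude} and the definition of $\Phi$, we have $\cN_R^{1/2}\lesssim\varrho^{C'}\phi_{r_{n_0}}$ and $\phi_{r_0}\lesssim\varrho^{C'}\cN_{R_0}^{1/2}$, where $C'$ depends only on $d$. Choosing $\eps'=\eps/(3C')$ proves Item~\eqref{i:good}.

For Item~\eqref{i:all}, we repeat the argument with~\eqref{e:loc2} and $\gamma=\frac{d-6}2$, without the factor $\kappa^{-4}$. For Item~\eqref{i:ray}, we restrict $z$ and $w$ to the line $\R\omega$, integrate with respect to length, and use~\eqref{e:loc1} with $\gamma=\frac{d-4}2$. \qed

\section{Higher order jets and proof of Theorem~\ref{t:generic}}\label{s:generic}

Put $n:=d-1$. For each coordinate $x_j$ and each sign, consider the part of $\partial K$ where the outer unit normal $\mathbf n$ satisfies $\pm\mathbf n_j\geq1/(2\sqrt d)$. It is the graph $\pm x_j=f(x')$ of a smooth function of the other coordinates, over a compact subset of $\R^n$. The interiors of these $2d$ charts cover $\partial K$.

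\begin{definition}\label{d:rank}
The body $K$ has \emph{rank at least $r$ at order $k$} if, at every point $x'$ of every chart and for all nonzero $v_1,\dots,v_{k-2}\in\R^n$, the bilinear form $D^kf(x')(v_1,\dots,v_{k-2},\cdot,\cdot)$ has rank at least $r$.
\end{definition}

\begin{proposition}\label{p:rank}
Let $k\geq3$ and suppose that $K$ has rank at least $r\geq1$ at order $k$. Then
\[
E(T)=O\big(T^{d-k+\frac{k-1}{1+\sigma}}\big),\qquad\sigma:=\frac r{(k-1)2^{k-1}}.
\]
\end{proposition}

\begin{proof}
The body $K_T:=K+T^{-1}K_0$ converges smoothly to $K$. Take a fixed smooth partition of unity near $K$, in which each function $\chi$ is supported either in the interior of $K$ or in a small ball adapted to one chart. We estimate $\sum\chi(x/T)$ over $x\in\Z^d\cap TK_T$. For an interior function, Poisson summation gives the corresponding integral up to $O(T^{-\infty})$.

For the other functions, $K_T$ is given on the support of $\chi$ by, say, $x_d\leq f(x')$. Here $f$ depends on $T$, and it satisfies the rank condition uniformly for large $T$. For $m\in\Z^n$, the Euler--Maclaurin formula gives
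\[
\sum_{x_d\leq Tf(m/T)}\chi\Big(\frac mT,\frac{x_d}T\Big)=T\int_{-\infty}^{f(m/T)}\chi\Big(\frac mT,s\Big)ds+\sum_{\nu=1}^kT^{1-\nu}b_\nu\Big(\frac mT\Big)\mathsf B_\nu\Big(Tf\Big(\frac mT\Big)\Big)+O(T^{1-k}),
\]
where $\mathsf B_\nu$ are the periodic Bernoulli functions and $b_\nu$ is bounded in $\mathcal C_c^\infty$. After summation over $m$, the first term gives the expected integral up to $O(T^{-\infty})$, and the last term gives $O(T^{d-k})$. Write each $b_\nu$ as a difference of nonnegative smooth weights $b$. By the inequalities of Koksma and Erd\H os--Tur\'an, the middle terms are bounded by finitely many expressions
\begin{equation}\label{e:ET}
CT^n\Big(\frac1J+\sum_{1\leq j\leq J}\frac{|\varphi(j)|}j\Big),\qquad\varphi(j):=T^{-n}\sum_{m\in\Z^n}b\Big(\frac mT\Big)e\Big(jTf\Big(\frac mT\Big)\Big),
\end{equation}
where $J\geq1$ is arbitrary. We claim that $|\varphi(j)|\lesssim(jT^{1-k})^\sigma$. The proposition then follows by choosing $J^{1+\sigma}=T^{(k-1)\sigma}$.

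To prove the claim, put $H:=c_0Tj^{-1/(k-1)}$, with $c_0$ small. We may assume $H\geq1$. We apply the Weyl--van der Corput inequality $k-2$ times, with shifts $v_1,\dots,v_{k-2}\in\Z^n\cap[-H,H]^n$. It bounds $|\varphi(j)|^{2^{k-2}}$ by a constant times the average of $|\varphi_v|$, where $\varphi_v$ is the normalized sum with differenced phase. The shifts with some $v_l=0$ contribute $O(H^{-n})$. For the others, the differenced phase is
\[
\mu T^2g_v(m/T),\qquad\mu:=jT^{1-k}\prod_l|v_l|\lesssim H^{-1}.
\]
The function $g_v$ has bounded derivatives, and its Hessian is within $O(c_0)$ of $D^kf(\frac{v_1}{|v_1|},\dots,\frac{v_{k-2}}{|v_{k-2}|},\cdot,\cdot)$.

A symmetric matrix of rank $r'$ has a nonzero principal minor of size $r'$. After a partition of unity, we may thus assume that the Hessian of $g_v$ in some set of $r'\geq r$ coordinates is uniformly nondegenerate. We apply Poisson summation in these coordinates. If $\mu T^2\geq1$, then $O((1+\mu T)^{r'})$ frequencies contribute $O((\mu T^2)^{-r'/2})$ each by stationary phase. The other frequencies have a smaller total, by integration by parts. Hence
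\[
|\varphi_v|\lesssim\mu^{\frac r2}+(\mu T^2)^{-\frac r2},
\]
and this bound is trivial if $\mu T^2<1$. As $r/2<n$, the average of $|v_l|^{-r/2}$ over $v_l\neq0$ is $O(H^{-r/2})$. We conclude that
\[
|\varphi(j)|^{2^{k-2}}\lesssim H^{-\frac r2}+(T^2/H)^{-\frac r2}\lesssim H^{-\frac r2},
\]
which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:generic}]
Let $s:=\lfloor\sqrt{2kd}\rfloor+1$. Let $\mathcal S$ be the set of symmetric $k$-linear forms $G$ on $\R^n$ such that $G(v_1,\dots,v_{k-2},\cdot,\cdot)$ has corank at least $s$ for some unit vectors $v_l$. For fixed $v_l$, the map $G\mapsto G(v_1,\dots,v_{k-2},\cdot,\cdot)$ is onto the symmetric matrices, because a directional derivative maps forms of one degree onto forms of the next lower degree. Hence $\mathcal S$ is a closed semialgebraic set of codimension at least
\[
\frac{s(s+1)}2-(k-2)(n-1)>n .
\]
In a given chart, the condition that $D^kf$ avoids $\mathcal S$ is open, by compactness. It is also dense. Indeed, as $x'$ ranges over a slightly larger chart, the set $\{G-D^kf(x'):G\in\mathcal S\}$ has measure zero. It is therefore enough to add to $f$ a small generic form of degree $k$, multiplied by a cutoff equal to one on the larger chart.

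Intersecting over the $2d$ charts, we obtain an open and dense set of bodies with rank at least $r:=n-s+1$ at order $k$. Since $d\geq16k$, we have $r\geq d-1-\sqrt{2kd}\geq d/2$. Thus $\frac{k-1}{1+\sigma}\leq k^22^k/d$, and Proposition~\ref{p:rank} gives the first assertion. For the second, take $k=\lfloor\log_2d-2\log_2\log_2d\rfloor$, so that $k^22^k\leq d$.
\end{proof}

\appendix

\section{A covering lemma for sublevel sets}\label{a:cover}

\begin{lemma}\label{l:cover}
Let $\phi$ be smooth near a compact set $X\subset\R^d$, with no zero of infinite order in $X$. Then there is $m$ such that, for all small $r>0$, the set $\{z\in X:|\phi(z)|\leq r^m\}$ is covered by $O(r^{3/4-d})$ cubes of side $r$.
\end{lemma}

\begin{proof}
By compactness, there is $m_0$ such that $\sum_{|\beta|\leq m_0}|\partial^\beta\phi|\gtrsim1$ near $X$.

Let $P$ be a polynomial of degree at most $m_0$ with supremum norm one on the unit cube. By Wongkew's theorem~\cite{Won}, the $\epsilon$-neighborhood of its zero set has volume $O(\epsilon)$ in this cube, with a constant depending only on $d$ and $m_0$. So the zero set meets $O(L^{d-1})$ of the $L^d$ closed subcubes of side $1/L$. Fix an integer $L\geq2$ for which this number is at most $L^{d-3/4}$. These polynomials form a compact set. Hence there is $c_L>0$ such that each of them satisfies $|P|\geq c_L$ on all but at most $L^{d-3/4}$ subcubes.

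On a cube of side $\rho$ near $X$, the function $\phi$ differs by $O(\rho^{m_0+1})$ from its Taylor polynomial of degree $m_0$, whose supremum norm on the cube is $\gtrsim\rho^{m_0}$. Thus there is $\rho_0>0$ such that, for $\rho\leq\rho_0$, one has $|\phi|\gtrsim\rho^{m_0}$ on all but at most $L^{d-3/4}$ subcubes of side $\rho/L$. Start from a finite cover of $X$ by cubes of side $\rho_0$, and keep subdividing the exceptional cubes until their side is at most $r$. This leaves $O(r^{3/4-d})$ cubes, outside of which $|\phi|\gtrsim r^{m_0}$ on $X$. The lemma follows with $m=m_0+1$.
\end{proof}

\end{document}
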